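\documentclass[12pt]{article}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\pr}{pr}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\title{\bf Efficient clustering of multipartite networks\\ below the Kesten--Stigum threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two predictions organise the theory of clustering in sparse networks: efficient algorithms fail below the Kesten--Stigum threshold, where spectral methods break down, and no efficient algorithm is more accurate than belief propagation. This paper disproves the first for multipartite block models with known node types, and the second for the general stochastic block model. For every $K\ge4$ we give a $K$-partite model, with independent edges, bounded expected degrees and finitely many communities, whose exact recovery threshold for beating chance lies strictly below the Kesten--Stigum threshold. Their ratio tends to zero with $K$. An embedding computed by Gaussian elimination attains both this threshold and the optimal accuracy. We then construct an ordinary block model, with no side information, in which a polynomial-time algorithm has accuracy $1-\varepsilon$ and belief propagation has accuracy at most $\varepsilon$. Both constructions use zeros in the matrix of edge probabilities.
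\end{abstract}

\section{Introduction}
In a multipartite network each node has a type, such as drug, disease or protein, and edges join nodes of different types. \citet{modell} ask how knowledge of the types can be put to use. They show that a spectral embedding places each type near its own subspace, and obtain uniformly consistent estimates when degrees grow at least logarithmically. Many networks are sparser than this, and their data analysis sets aside nodes of degree below five. For such networks a more basic question arises: what can be learned in polynomial time, and do spectral methods, suitably refined, learn all of it?

The accepted answer comes from \citet{kz} and \citet{dkmz}. It has two parts. First, communities can be estimated efficiently, better than by chance, only above the \emph{Kesten--Stigum threshold}, at which linearised belief propagation starts to work. Second, in a general stochastic block model no efficient method is more accurate than belief propagation \citep[Section II D]{dkmz}. Algorithms reaching the threshold are known \citep{massoulie,mns,blm,as}, and \citet{lmr} extend both the threshold and the algorithms to models with node types. Below it, exhaustive search can succeed \citep{bmnn}, but low-degree polynomials fail \citep{hs,sw}. For a number of communities exceeding the square root of the number of nodes, the threshold can be crossed efficiently \citep{cmsw}. We know of no earlier efficient algorithm that crosses it in a block model with independent edges and a fixed number of communities.

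We show that four known node types suffice. Our models have latent positions in a plane over a finite field, and each edge certifies one linear equation whose coefficients are determined by the types of its endpoints. Solving these equations gives an embedding of the nodes. Theorem~\ref{thm:main} finds the exact point at which estimation becomes possible, and shows that clustering this embedding is asymptotically optimal everywhere beyond it. The whole of the predicted hard phase is therefore easy. With enough types, almost all nodes are classified correctly at an arbitrarily small fraction of the Kesten--Stigum threshold. Theorem~\ref{thm:untyped} dispenses with knowledge of the types and refutes the second prediction, by an arbitrarily wide margin.

Gaussian elimination is a familiar exception to hardness predictions when the data are parity checks on three or more variables; see \citet[Section 1.1.4]{bbkmw}. Algebraic constructions also separate reconstruction from the second eigenvalue on trees \citep{mossel,km}, although there belief propagation is itself optimal. What is new here is that the exception occurs within the block model, where observations are independent and pairwise. Like its predecessors, our method relies on exact constraints, and we do not claim that it tolerates a positive fraction of spurious edges. We leave open both predictions for models with all edge rates positive, and the first prediction for models with equal expected degrees and no observed types.

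\subsection{Notation}
We write $[n]=\{1,\ldots,n\}$ and $x_+=\max(x,0)$. Throughout, $p$ is a prime, $\F$ is the field with $p$ elements, $q=p^2$, $K\ge4$ and $L=K-1$. Limits are taken as $n\to\infty$ with all other parameters fixed. An event holds \emph{with high probability} if its probability tends to one. Algorithms may use the model parameters.

\section{Preliminaries}
We recall how estimators are assessed and how the two predictions are computed.

\subsection{Accuracy and local estimators}
In a sparse stochastic block model, nodes are assigned independently to finitely many communities. Edges then occur independently, with probabilities of order at most $1/n$ that depend on the communities of their endpoints. The \emph{accuracy} of an estimator is the proportion of nodes it assigns to the correct community, maximised over relabellings of the communities. When types are observed, each community belongs to one type, and estimation and relabelling take place within types.

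\begin{definition}[Local estimator]
Reveal the community of each node independently with probability $\eta$. An estimator is \emph{$(t,\eta)$-local} if its output at each node is a fixed function of the ball of radius $t$ around that node, marked with the observed types, the revealed communities and independent random seeds.
\end{definition}

Belief propagation run for $t$ rounds is such an estimator. Its accuracy in the limit $n\to\infty$, then $t\to\infty$, then $\eta\to0$, is the predicted optimum among efficient algorithms.

\subsection{The Kesten--Stigum threshold with known types}
Suppose that each type has $q$ equally likely communities, and that a node of type $k$ has on average $c_{k\ell}$ neighbours of type $\ell$, whatever its community. Let $\Pi_{k\ell}$ be the transition matrix from its community to that of such a neighbour, with $1/q$ subtracted from each entry.

\begin{definition}[Kesten--Stigum ratio; see \citealp{lmr}]
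The \emph{Kesten--Stigum ratio} is the limit, as $t\to\infty$, of the $t$th root of
\begin{equation}\label{eq:ks}
\sum_{k_0,\ldots,k_t}c_{k_0k_1}\cdots c_{k_{t-1}k_t}\,
\|\Pi_{k_0k_1}\cdots\Pi_{k_{t-1}k_t}\|_{\mathrm F}^2 .
\end{equation}
The model is below the Kesten--Stigum threshold if this ratio is less than one.
\end{definition}

\section{Multipartite networks with a finite latent geometry}

\subsection{A four-partite example}
Take four types with $n$ nodes each, and give every node two hidden, independent, uniform bits $(\sigma,\tau)$. The pairs of types $\{1,2\}$ and $\{3,4\}$ compare $\sigma$, the pairs $\{1,3\}$ and $\{2,4\}$ compare $\tau$, and the pairs $\{1,4\}$ and $\{2,3\}$ compare $\sigma+\tau$ modulo two. Two nodes of different types are joined with probability $2c/n$ if they agree in the bit being compared, and are never joined otherwise.

As in the example of obscured communities in \citet[Section 5.1]{modell}, no bipartite subgraph distinguishes all four communities of a type. For $c<1$ each such subgraph has only small components, and any one of the three bits at a node is independent of any other. Yet two of them determine the third. We will see that this is enough for efficient estimation once $c$ exceeds about $0.964$.

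\subsection{The general model}
Fix vectors $a_{k\ell}=a_{\ell k}\in\F^2$, for distinct $k,\ell\in[K]$, such that for each $k$ the $L$ vectors $a_{k\ell}$ are pairwise linearly independent. The example has $K=4$ and $p=2$. For any $K$ and $p\ge K$, one can take $a_{k\ell}=(1,k+\ell)^\top$.

\begin{definition}[Finite-plane block model]\label{def:model}
Let $V=V_1\cup\cdots\cup V_K$ be a known partition with $|V_k|=n$, and let the labels $X_i$, $i\in V$, be independent and uniform on $\F^2$. Nodes $i\in V_k$ and $j\in V_\ell$, with $k\ne\ell$, are \emph{compatible} if $a_{k\ell}^\top X_i=a_{k\ell}^\top X_j$. Given $X$, the graph $A$ contains each compatible pair independently with probability $cp/n$, and has no other edges. A community consists of the nodes with a given type and label.
\end{definition}

Here $c_{k\ell}=c$ for $k\ne\ell$, and $\Pi_{k\ell}$ is the orthogonal projection onto the mean-zero functions of $a_{k\ell}^\top x$. Linear independence gives $\Pi_{k\ell}\Pi_{\ell m}=0$ unless $m=k$. Hence \eqref{eq:ks} equals $KL(p-1)c^t$, and \emph{the Kesten--Stigum ratio is $c$}. The usual methods do fail for $c<1$.

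\begin{proposition}\label{prop:fail}
Let $c<1$. There are constants $C,\delta>0$ such that the following hold.
\begin{enumerate}
\item[(a)] For all $t$ and $\eta>0$, every $(t,\eta)$-local estimator has accuracy at most $1/q+C\eta$ with high probability.
\item[(b)] For all distinct nodes $u,v$ and all real polynomials $\varphi$ of degree at most $\delta n$ in the entries of $A$,
\[
\bigl|E\bigl[\varphi(A)\{1(X_u=X_v)-1/q\}\bigr]\bigr|\le Cn^{-1/2}\{E\varphi(A)^2\}^{1/2}.
\]
\end{enumerate}
\end{proposition}

Part (b) covers the inner products of any embedding obtained by applying a polynomial filter of degree $o(n)$ to the adjacency or non-backtracking matrix, with arbitrary type-dependent weights. All proofs are in the appendix.

\section{Kernel embedding of multipartite graphs}
We replace the leading real eigenvectors of spectral embedding by a null space over $\F$.

\begin{definition}[Kernel embedding]
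Let $\cK$ be the space of all $y\in(\F^2)^V$ such that
\begin{equation}\label{eq:kernel}
a_{k\ell}^\top(y_i-y_j)=0\qquad\text{for every edge }\{i,j\},\ i\in V_k,\ j\in V_\ell .
\end{equation}
Given a basis $y^{(1)},\ldots,y^{(r)}$ of $\cK$, the \emph{kernel embedding} of node $i$ is $\hat Y_i=(y_i^{(1)}\ \cdots\ y_i^{(r)})\in\F^{2\times r}$.
\end{definition}

Since $X\in\cK$, there is one vector $b$ with $X_i=\hat Y_ib$ for all $i$. Thus $a^\top\hat Y_i=a^\top\hat Y_j$ implies $a^\top X_i=a^\top X_j$, for any $a\in\F^2$. The space $\cK$ has dimension of order $n$, so it does not single out $X$. Algorithm~\ref{alg} looks instead for large sets of nodes on which a projection of the embedding is constant. With $O(n)$ edges it takes $O(n^3)$ operations.

\begin{algorithm}[ht]
\caption{Multipartite kernel clustering}\label{alg}
\textbf{Input:} graph $A$, partition $V_1,\ldots,V_K$, vectors $a_{k\ell}$.
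\begin{algorithmic}[1]
\STATE Compute the kernel embedding by Gaussian elimination.
\STATE For each $k$ and $\ell\ne k$, divide $V_k$ into classes according to the value of $a_{k\ell}^\top\hat Y_i$, and retain the $p$ largest.
\STATE For each $k$, form the \emph{cores}: the non-empty intersections of $L$ retained classes in $V_k$, one for each $\ell$.
\STATE Assign each $i\in V_k$ to a core in $V_k$, chosen uniformly from those that lie in every retained class containing $i$.
\end{algorithmic}
\textbf{Output:} the assignment, or an arbitrary one if step 4 fails or some type does not have $q$ cores.
\end{algorithm}

\subsection{Estimation theory}
For $h\ge0$, define
\[
f(h)=1-(L-1)e^{-(L-1)h}+(L-2)e^{-Lh},\qquad F(h)=\int_0^hf(s)\,ds,\qquad
c_*=\inf_{h>0}\frac{h^2}{2F(h)} .
\]
For $c>c_*$, let $h(c)$ be the largest solution of $h=cf(h)$, and put
\[
\alpha(c)=E\,p^{-(2-Z)_+},\qquad Z\sim\mathrm{Binomial}(L,1-e^{-h(c)}).
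\]

\begin{theorem}\label{thm:main}
For every $K\ge4$, we have $1/L\le c_*<\min(1,4/L)$, and in the finite-plane block model:
\begin{enumerate}
\item[(a)] if $c<c_*$, the accuracy of every estimator tends to $1/q$ in probability;
\item[(b)] if $c>c_*$, the accuracy of Algorithm~\ref{alg} tends to $\alpha(c)>1/q$ in probability;
\item[(c)] if $c>c_*$ and $\varepsilon>0$, every estimator has accuracy at most $\alpha(c)+\varepsilon$ with high probability.
\end{enumerate}
Moreover, for each fixed $c>0$, $\alpha(c)\to1$ as $K\to\infty$.
\end{theorem}

Parts (a) and (c) place no limit on computation. Numerically, $c_*\approx0.964$ for four types and $c_*\approx0.66$ for six. Throughout the interval $(c_*,1)$, the methods of Proposition~\ref{prop:fail} fail and Algorithm~\ref{alg} is optimal.

\begin{remark}[Rigidity]
Equation \eqref{eq:kernel} asks for a drawing of the graph in a plane, with each edge in a prescribed direction. This is a finite analogue of parallel redrawing in rigidity theory. For large $K$, the critical mean degree $Lc_*$ is numerically close to $3.588$, the rigidity threshold of a random graph found by \citet{kmt}. See \citet{peled} for related rank calculations in generic position.
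\end{remark}

\section{Clustering when the types are unknown}
We now hide the types, and add edges from which most of them can be deduced. Approximate estimates of the types are not enough, because even one false equation can remove $X$ from $\cK$.

\begin{definition}[Scaffolded block model]\label{def:scaffold}
Give each of $4Kn$ nodes an independent, uniform community $(k,r,x)\in[K]\times[4]\times\F^2$, and call $(k,r)$ its type and $x$ its label. Split the six pairs in $[4]$ into three perfect matchings, and let $\omega_k(r,r')$ equal $k$, $2K+1-k$ or $3K$ according to the matching that contains $\{r,r'\}$. Fix $D>0$ and $c=1/2$. Nodes in communities $(k,r,x)$ and $(\ell,r',x')$ are joined independently with probability
\[
\begin{cases}
D\,\omega_k(r,r')/n & \text{if } k=\ell,\ r\ne r',\\
cp/n & \text{if } k\ne\ell,\ r=r',\ a_{k\ell}^\top x=a_{k\ell}^\top x',\\
0 & \text{otherwise.}
\end{cases}
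\]
Only the graph is observed.
\end{definition}

This is an ordinary stochastic block model. Its $4Kq$ communities are equally likely, and all have limiting expected degree $(5K+1)D+L/2$. It consists of four finite-plane models, tied together by \emph{scaffold} edges, those of the first kind, which ignore the labels.

\begin{theorem}\label{thm:untyped}
For every $\varepsilon>0$ there is a scaffolded block model in which:
\begin{enumerate}
\item[(a)] a polynomial-time algorithm, given only the graph, has accuracy at least $1-\varepsilon$ with high probability;
\item[(b)] for all small enough $\eta>0$ and all $t$, every $(t,\eta)$-local estimator has accuracy at most $\varepsilon$ with high probability, even if it is told all the types. The bound of Proposition~\ref{prop:fail}(b) also holds for the labels.
\end{enumerate}
\end{theorem}

The algorithm estimates the types by spectral clustering, discards the nodes whose types are not well supported by their neighbours, and computes the kernel embedding of the rest. Belief propagation is therefore not optimal among polynomial-time algorithms for the general stochastic block model, even with equal community sizes and equal expected degrees.

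\appendix
\section*{Appendix}

Call an assignment of communities \emph{balanced} if every community has size within $n^{2/3}$ of $n/q$. For large $n$ this fails with probability at most $\exp(-n^{1/4})$.

We use the standard branching-process approximation for sparse inhomogeneous graphs \citep{bjr}. Given any balanced $X$, the balls of fixed radius around a fixed number of distinct nodes are disjoint with high probability, and converge jointly to independent trees. In these trees a node of type $k$ has a Poisson$(c)$ number of children of each type $\ell\ne k$, with labels independent and uniform among those compatible with its own. By Chebyshev's inequality, the average over a community of a bounded function of such balls converges in probability to its mean on the tree. The law of the tree with labels erased does not depend on the root label. Finally, with high probability the maximum degree is $O(\log n)$, so all balls of fixed radius have $o(n)$ nodes.

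\section{Proof of Proposition~\ref{prop:fail}}\label{app:fail}

\paragraph{Part (a).}
On the tree of depth $t$, given the observations, the labels are uniform among the solutions of \eqref{eq:kernel} that agree with the revealed labels. Let $v_t$ be the probability that these equations determine a given projection $a_{k\ell}^\top X_{\rm root}$. This happens exactly when the root is revealed, or its projection is determined through a child of type $\ell$, or two other projections are determined through children. The children that determine a projection form independent Poisson counts, one for each type. Hence $v_0=\eta$ and $v_{t+1}\le\eta+f(cv_t)$, because
\begin{equation}\label{eq:f}
1-f(h)=e^{-h}\pr\{\mathrm{Binomial}(L-1,1-e^{-h})\le1\}.
\end{equation}
By \eqref{eq:f}, $f$ is increasing and $f(h)\le\min(Lh,\,h+L^2h^2)$. For small $\eta$, induction gives $v_t\le2\eta/(1-c)$ for all $t$. So, except with probability $O(\eta)$, the root is unrevealed and no child determines a projection, and then its label is conditionally uniform on $\F^2$. Apply the law of large numbers above to each of the finitely many relabellings. Larger $\eta$ are covered by increasing $C$.

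\paragraph{Part (b).}
We construct a dual certificate, following the approach of \citet{sw}. Put $g=1(X_u=X_v)-1/q$ and $\theta=cp/n$. For a set $J$ of pairs of nodes of different types, let $C_J$ be the event that all pairs in $J$ are compatible. Define
\[
\gamma(J)=E(g\mid C_J),\quad
\hat\gamma(J)=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\gamma(J'),\quad
W=\sum_{|J|\le\delta n}\hat\gamma(J)\,1_{C_J}\prod_{e\in J}\frac{A_e-\theta}{1-\theta}.
\]
For a monomial $A^I=\prod_{e\in I}A_e$ with $|I|\le\delta n$, conditioning on $X$ gives
\[
E(WA^I)=\sum_{J\subseteq I}\hat\gamma(J)\,\theta^{|I|}\pr(C_I)=\gamma(I)\,\theta^{|I|}\pr(C_I)=E(gA^I).
\]
So $E(g\varphi)=E(W\varphi)$, and it suffices to show $EW^2=O(1/n)$. The terms of $W$ are orthogonal given $X$, whence
\begin{equation}\label{eq:W}
EW^2=\sum_{|J|\le\delta n}\hat\gamma(J)^2\pr(C_J)\{\theta/(1-\theta)\}^{|J|}.
\end{equation}

If $u$ and $v$ are not connected in $J$, translating all labels in the component of $u$ shows that $\gamma(J)=0$. Components containing neither $u$ nor $v$ do not affect $\gamma$. Nor do the edges at a node $i\notin\{u,v\}$ that has degree one, or has degree two with neighbours of different types: given the other labels, the constraints at $i$ hold with a constant probability. Therefore $\hat\gamma(J)=0$ unless $J$ is connected, contains $u$ and $v$, and every other node has either degree at least three, or two neighbours of the same type.

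Such a $J$ is a union of $m$ paths, possibly closed, whose endpoints are $u$, $v$ and the $b$ other nodes of degree at least three. Each path alternates between two types. If $J$ has cycle rank $r$, then $m=b+r+1$, and $2m\ge3b+2$ gives $b\le2r$. For $J'\subseteq J$, removing leaves shows that $\gamma(J')$ depends only on which paths lie wholly in $J'$. Thus $|\hat\gamma(J)|\le2^m$. Considering a spanning tree gives $\pr(C_J)\le p^{r-|J|}$.

Fix $c'\in(c,1)$. For large $n$, the term of $J$ in \eqref{eq:W} is at most $4^mp^r(c'/n)^{|J|}$. Between given endpoints there are at most $Ln^{s-1}$ alternating paths of length $s$, and $\sum_{s\ge1}Ln^{s-1}(c'/n)^s\le L/\{(1-c')n\}$. Consequently,
\[
EW^2\le\sum_{r+1\le\delta n}\ \sum_{b\le2r}4^mp^r\,\frac{(Kn)^b}{b!\,m!}\left\{\frac{L(b+2)^2}{(1-c')n}\right\}^m
\le\sum_{1\le s\le\delta n}\left(\frac{C_1s}{n}\right)^s .
\]
The last step takes $s=r+1$ and uses $(b+2)^{2m}/(b!\,m!)\le e^{2(b+2)}(b+2)^{r+1}$. With $\delta=1/(2C_1)$, the sum is at most $\sum_s(C_1s/n)2^{1-s}=O(1/n)$. \qed

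\section{Proof of Theorem~\ref{thm:main}}
We first bound the dimension of $\cK$ from above. Below $c_*$, this bound controls a likelihood ratio. Above $c_*$, it forces the embedding to be constant on large sets.

\subsection{The limiting functions}
The bound $f(h)\le Lh$ gives $c_*\ge1/L$. Integration gives
\[
F(h)=h-2/L+e^{-(L-1)h}-(1-2/L)e^{-Lh}>h-2/L,
\]
so the choice $h=4/L$ shows $c_*<4/L$. Also $F(h)=h^2/2+(L^2-3L+1)h^3/6+O(h^4)$, so $c_*<1$ for $L\ge3$.

The function $f''(h)=e^{-Lh}\{L^2(L-2)-(L-1)^3e^h\}$ is first positive and then negative. Since $hf'-f$ has derivative $hf''$, starts at $0$ and tends to $-1$, the ratio $f(h)/h$ strictly increases and then strictly decreases to zero. For $c>c_*$ the function $F(h)-h^2/(2c)$ has a positive maximum. Its unique maximiser is therefore $h(c)\in(0,c)$, which is continuous in $c$. In particular $\alpha(c)>1/q$. For fixed $c$ and large $K$ we have $f(c/2)>1/2$, so $h(c)>c/2$, and $\alpha(c)\to1$.

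Write $w(c)=h(c)/c$, and define
\begin{align*}
\psi(h)&=2-Lh+LF(h)=Le^{-(L-1)h}-(L-2)e^{-Lh},\\
\beta_\eta(c)&=\max_{0\le w\le1}\{(1-\eta)\psi(cw)-Lc(1-w)^2/2\}.
\end{align*}
Substituting $h=cw$ gives
\begin{equation}\label{eq:beta}
\beta_\eta(c)=2-\frac{Lc}2-2\eta+\max_{0\le h\le c}\left[L\left\{F(h)-\frac{h^2}{2c}\right\}+\eta\{2-\psi(h)\}\right].
\end{equation}
For $\eta=0$ and $c>c_*$ the maximiser $w=w(c)$ is unique. The envelope theorem and $\psi'=-L(1-f)$ give $\beta_0'(c)=-Lw(1-w)-L(1-w)^2/2=-L(1-w^2)/2$. The definition shows that $\beta_0(c)\to0$ as $c\to\infty$. Hence
\begin{equation}\label{eq:area}
\beta_0(c)=\frac L2\int_c^\infty\{1-w(s)^2\}\,ds\qquad(c>c_*).
\end{equation}

\subsection{The dimension of the kernel}
Let $U\subseteq V$ contain each node independently with probability $\eta$, and let $\cK_U=\{y\in\cK:y_i=0\text{ for }i\in U\}$. The next proof adapts the interpolation of \citet{bgt}, and the scheme of \citet{ass} with pinning, as applied to ranks by \citet{rank}.

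\begin{lemma}\label{lem:dim}
For $c\le1$ and $0\le\eta<1$, uniformly over balanced $X$,
\[
E(\dim\cK_U\mid X)\le Kn\,\beta_\eta(c)+o(n).
\]
\end{lemma}

\begin{proof}
We may assume $\eta>0$, since $\dim\cK\le\dim\cK_U+2|U|$ and $\beta_\eta\le\beta_0$. Generate $U$ by giving each node a Poisson$(\lambda)$ number of \emph{pins} $y_i=0$, where $1-e^{-\lambda}=\eta$.

One scalar equation changes the dimension by at most one. At a cost of $o(n)$ we may therefore assume that all communities have the same size $m=n/q+O(n^{2/3})$, and that each compatible pair of communities carries a Poisson$(cm/p)$ number of equations with independent uniform endpoints.

\emph{Step 1: separating the communities.} Take compatible communities $C,C'$ of types $k,\ell$. For $\tau\in[0,1]$, reduce the mean number of equations between them to $(1-\tau)cm/p$. Inside each of $C$ and $C'$, add a Poisson$\{\tau cm/(2p)\}$ number of equations $a_{k\ell}^\top(y_i-y_j)=0$ with independent uniform endpoints.

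Let $\mu$ and $\mu'$ be the laws of the linear form $y\mapsto a_{k\ell}^\top y_i$ on the current solution space, for $i$ uniform in $C$ and in $C'$. A new equation lowers the dimension by one unless its two forms coincide. The derivative in $\tau$ of the expected dimension is thus
\[
\frac{cm}{p}\,E\left\{(1-\langle\mu,\mu'\rangle)-\frac{1-\|\mu\|_2^2}2-\frac{1-\|\mu'\|_2^2}2\right\}
=\frac{cm}{2p}\,E\|\mu-\mu'\|_2^2\ge0 .
\]
Do this for every compatible pair in turn. Each community is compatible with $p$ communities of each other type, so we obtain $Kq$ separate systems of the following form. The system $S_m$ has $m$ nodes with their pins and, for each of $L$ pairwise independent vectors $a_\ell$, a Poisson$(cm/2)$ number of equations $a_\ell^\top(y_i-y_j)=0$ with independent uniform endpoints. Let $N_m$ be the expected dimension of its solution space. It suffices to prove $N_{m+1}-N_m\le\beta_\eta(c)+o(1)$.

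\emph{Step 2: independence.} Let $S'$ be $S_m$ with the mean $cm/2$ replaced by $cm^2/\{2(m+1)\}$, and let $N'$ be its expected dimension. Call a form \emph{frozen} if it vanishes on all solutions of $S'$. Fix $\ell_1,\ldots,\ell_r$, and choose nodes $i_1,\ldots,i_r$ independently and uniformly. We claim that, with probability $1-o(1)$, the unfrozen forms among $a_{\ell_s}^\top y_{i_s}$, $s\in[r]$, are linearly independent on the solution space.

If they are not, then for some $s$, pinning $i_1,\ldots,i_{s-1}$ strictly lowers the dimension of the projection of the solution space onto the coordinate $y_{i_s}$. But $S'$ has a Poisson$(\lambda m)$ number of uniformly placed pins, so $s-1$ more change its law by $o(1)$ in total variation. The dimension of the projection lies in $\{0,1,2\}$, so its expectation changes by $o(1)$. As it cannot increase, it decreases with probability $o(1)$. This proves the claim.

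\emph{Step 3: adding a node.} Let $u_\ell$ be the proportion of nodes $i$ for which $a_\ell^\top y_i$ is frozen. Below we add Poisson numbers of equations with bounded means, so Step 2 applies with an error $o(1)$ in expectation.

We obtain $S_m$ from $S'$ by adding, for each $\ell$, a Poisson number of equations with mean $c/2+o(1)$. Each lowers the dimension by one unless both its forms are frozen. Hence
\[
N_m-N'=-\frac c2\sum_\ell E(1-u_\ell^2)+o(1).
\]
We obtain $S_{m+1}$ from $S'$ by adding a node with its pins and, for each $\ell$, a Poisson number of equations to uniform old nodes, with mean $c+o(1)$. An equation to a frozen form requires $a_\ell^\top y_{m+1}=0$. For each permitted value of $y_{m+1}$, the remaining equations impose independent affine conditions on the old variables. With $H=c\sum_\ell u_\ell$, the permitted values form a space of conditional expected dimension $(1-\eta)\Psi+o(1)$, where
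\[
\Psi=2e^{-H}+\sum_\ell(e^{cu_\ell}-1)e^{-H}=\sum_\ell e^{cu_\ell-H}-(L-2)e^{-H}.
\]
Thus $N_{m+1}-N'=E\{(1-\eta)\Psi-c\sum_\ell(1-u_\ell)\}+o(1)$. Subtracting,
\[
N_{m+1}-N_m=E\Bigl\{(1-\eta)\Psi-\frac c2\sum_\ell(1-u_\ell)^2\Bigr\}+o(1).
\]
For fixed $H$, the function $u\mapsto(1-\eta)e^{cu-H}-c(1-u)^2/2$ has second derivative at most $c^2-c\le0$ on $[0,H/c]$. Replacing each $u_\ell$ by their average therefore does not decrease the expression in braces, and makes it at most $\beta_\eta(c)$.
\end{proof}

\subsection{Proof of part (a)}
Let $c<c_*$, let $M$ be the number of edges, and put $R=\dim\cK_U-2Kn+M+2|U|$. Counting equations shows $R\ge0$. We have $EM=KLcn/2$, $F(h)\le h^2/(2c_*)$ and $2-\psi(h)\le Lh$. Lemma~\ref{lem:dim} and \eqref{eq:beta} give
\begin{equation}\label{eq:R}
ER\le KLn\max_{h\ge0}\left\{\eta h-\Bigl(\frac1c-\frac1{c_*}\Bigr)\frac{h^2}2\right\}+o(n)=C_2\eta^2n+o(n),
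\end{equation}
where $C_2$ does not depend on $\eta$.

Let $Q$ be the law of $(A,U,X_U)$ when instead every pair of nodes of different types is joined with probability $c/n$, independently of the labels. There are $N_0=KLn^2/2$ such pairs. A balanced labelling $y$ has $N(y)=N_0/p+o(n^2)$ compatible pairs. For any outcome $(A,U,\xi)$ with $M\le n^{3/2}$,
\begin{equation}\label{eq:lr}
\frac{\pr(A,U,X_U=\xi,\,X\text{ balanced})}{Q(A,U,\xi)}
=\sum_y\frac{p^{-2Kn}(cp/n)^M(1-cp/n)^{N(y)-M}}{p^{-2|U|}(c/n)^M(1-c/n)^{N_0-M}}\le p^Re^{o(n)},
\end{equation}
since the sum is over the at most $p^{\dim\cK_U}$ balanced $y\in\cK$ with $y_U=\xi$.

Accuracy is always at least $1/q$. Suppose that, along a subsequence, an estimator $\hat X(A)$ has accuracy at least $1/q+\varepsilon$ with probability at least $\varepsilon$. By fixing its seed we may take it to be deterministic. Let $\mathcal E$ be the event that, for some type $k$ and permutation $\pi$ of $\F^2$,
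\[
|\{i\in U\cap V_k:\pi(\hat X_i)=X_i\}|\ge\eta n(1/q+\varepsilon/2).
\]
As $U$ is independent of $(A,X)$, we have $\pr(\mathcal E)\ge\varepsilon-o(1)$. Under $Q$ each count is Binomial$(n,\eta/q)$, so $Q(\mathcal E)\le K\,q!\,e^{-\kappa\eta n}$, with $\kappa>0$ depending only on $\varepsilon$ and $q$. Markov's inequality, \eqref{eq:R} and \eqref{eq:lr} now give
\[
\varepsilon/2-o(1)\le\exp\{2C_2\eta^2n\log(p)/\varepsilon-\kappa\eta n+o(n)\}.
\]
This is false for small enough $\eta>0$. \qed

\subsection{Proof of part (b)}
Let $c>c_*$ and condition on a balanced $X$. Define
\[
T_t(i)=\{y_i:y\in\cK,\ y\text{ vanishes at distance at least }t\text{ from }i\}.
\]
This subspace of $\F^2$ depends only on the ball of radius $t$. For $i\in V_k$, say that $(i,\ell)$ is \emph{$t$-rigid} if $a_{k\ell}^\top$ annihilates $T_t(i)$, and let $w_t$ be the probability of this at the root of the limiting tree.

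On a tree, $T_{t+1}(i)$ is cut out by the equations $a_{k\ell}^\top y_i=0$, for those $\ell$ such that $i$ has a child $j$ of type $\ell$ with $(j,k)$ $t$-rigid in its own subtree. The number of such $\ell$ is Binomial$(L,1-e^{-cw_t})$. By \eqref{eq:f}, $w_0=1$ and $w_{t+1}=f(cw_t)$. Therefore, as $t\to\infty$,
\begin{equation}\label{eq:tree}
w_t\downarrow w(c),\qquad E\,|T_t({\rm root})|^{-1}\downarrow\alpha(c).
\end{equation}

Call a compatible pair $i\in V_k$, $j\in V_\ell$ \emph{linked} if $a_{k\ell}^\top\hat Y_i=a_{k\ell}^\top\hat Y_j$, and let $\rho_n(c)$ be the expected proportion of compatible pairs that are linked. We find its limit by an area argument of the kind used in coding theory \citep{mmu}.

\begin{lemma}\label{lem:linked}
For every $c>c_*$, $\rho_n(c)\to w(c)^2$.
\end{lemma}

\begin{proof}
If $i,j$ are linked and at distance at least $t$, then both $(i,\ell)$ and $(j,k)$ are $t$-rigid. Only $o(n^2)$ pairs are closer, so $\limsup\rho_n(s)\le w(s)^2$ for all $s>c_*$.

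Adding a compatible pair to the graph lowers $\dim\cK$ by one exactly when that pair is not linked. There are $\{1+o(1)\}KLn^2/(2p)$ compatible pairs. Differentiating in the edge probability, $d_n(s)=E\dim\cK/(Kn)$ satisfies
\[
d_n'(s)=-\{L/2+o(1)\}\{1-\rho_n(s)\},
\]
uniformly for bounded $s$. Fix $c_0\in(c_*,\min(c,1))$ and $c_1>c$. Integrate from $c_0$ to $c_1$, and use $d_n(c_1)\ge0$, Lemma~\ref{lem:dim} at $c_0$, and \eqref{eq:area}. This gives
\[
\limsup_n\int_{c_0}^{c_1}\{w(s)^2-\rho_n(s)\}\,ds\le\int_{c_1}^\infty\{1-w(s)^2\}\,ds .
\]
The negative part of the integrand on the left tends to zero boundedly, and the right side tends to zero as $c_1\to\infty$. Hence $\rho_n\to w^2$ in $L^1[c_0,c]$. Since $\rho_n$ is non-decreasing and $w$ is continuous, $\liminf\rho_n(c)\ge w(c)^2$.
\end{proof}

Now let $t=t_n$ tend to infinity slowly enough that the local approximations remain valid, with the limits in \eqref{eq:tree}. For $k\ne\ell$ and $s\in\F$, put
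\[
B_{k\ell s}=\{i\in V_k:a_{k\ell}^\top X_i=s,\ (i,\ell)\text{ is $t$-rigid}\}.
\]
With high probability each of these sets has $\{w(c)+o(1)\}n/p$ nodes, and all but $o(n^2)$ linked pairs lie in the products $B_{k\ell s}\times B_{\ell ks}$. By Lemma~\ref{lem:linked} and Markov's inequality, with high probability all but $o(n^2)$ pairs in these products are linked. Some $j\in B_{\ell ks}$ is then linked to all but $o(n)$ nodes of $B_{k\ell s}$, and those nodes lie in one class in step 2 of the algorithm.

If $(i,\ell)$ is not $t$-rigid, some $y\in\cK$ supported within distance $t$ of $i$ has $a_{k\ell}^\top y_i\ne0$. The class of $i$ lies in the support of $y$, so it has $o(n)$ nodes. Also $a_{k\ell}^\top X_i$ is constant on each class. The retained classes are therefore subsets of the sets $B_{k\ell s}$, one for each $s$, each missing only $o(n)$ nodes.

A core lies in a single community, because two projections determine a label. Each community meets just one retained class for each $\ell$, and has a positive proportion of nodes with $T_t(i)=0$. So each community contains exactly one core. For all but $o(n)$ nodes $i$, the cores eligible in step 4 are those with labels in $X_i+T_t(i)$. Such nodes are classified correctly, independently given the graph, with probabilities $|T_t(i)|^{-1}$. By \eqref{eq:tree}, the proportion correct tends to $\alpha(c)$. Part (c) shows that no other relabelling does asymptotically better. \qed

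\subsection{Proof of part (c)}
Fix $t$, a type $k$, a permutation $\pi$ of $\F^2$ and an estimator $\hat X$. Sample a fixed number $m$ of nodes uniformly from $V_k$, and let $S$ be the set of nodes at distance less than $t$ from the sample. With high probability the $m$ balls of radius $t$ are disjoint, $|S|\le\log n$, and each community has $n/q+O(n^{2/3})$ nodes outside $S$.

Condition on $A$, $\hat X$, the sample and the labels outside $S$. The conditional law of $X_S$ is proportional to $1(X\in\cK)(1-cp/n)^{N(X)}$, where $N(X)$ counts compatible pairs. Changing $X_S$ changes $N(X)$ by $O(n^{2/3}\log n)$. Up to $o(1)$ in total variation, this law is therefore uniform on a coset of the vectors in $\cK$ supported on $S$. That space is a direct sum over the $m$ balls, so the sampled labels are asymptotically independent, each uniform on a coset of $T_t(i)$.

By Chebyshev's inequality, the proportion of sampled nodes with $\pi(\hat X_i)=X_i$ exceeds $E|T_t({\rm root})|^{-1}+\varepsilon/3$ with probability $O(m^{-1}\varepsilon^{-2})+o(1)$. The same bound applies to the probability that it differs from the proportion in $V_k$ by more than $\varepsilon/3$. Let $n\to\infty$ and then $m\to\infty$, choose $t$ large in \eqref{eq:tree}, and take a union bound over $k$ and $\pi$. \qed

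\section{Proof of Theorem~\ref{thm:untyped}}
The nodes that we discard will depend on the graph. We therefore need a guarantee for the kernel embedding that holds for all large induced subgraphs at once.

\begin{lemma}\label{lem:robust}
Consider the finite-plane model given a balanced assignment, allowing type sizes $n+O(n^{2/3})$. Let $\zeta>0$, $\theta_0=5\log(q+1)/(Lc)$ and $\theta=\theta_0+\zeta$. With high probability the following holds for all $S\subseteq V$ with $|V\setminus S|\le\zeta n$. Compute the kernel embedding of the subgraph induced by $S$, group the nodes of each $S\cap V_k$ by the value of $\hat Y_i$, and take the $q$ largest groups as communities, assigning other nodes arbitrarily. The accuracy is then at least $1-9\theta-o(1)$.
\end{lemma}

\begin{proof}
Let $N=\{1+o(1)\}KLn^2/(2p)$ be the number of compatible pairs. There are $(q+1)^{|V|}$ choices of $S$ and $y\in(\F^2)^S$. If $y$ violates the equations of at least $\theta_0N/2$ compatible pairs in $S$, the probability that none of them is an edge is at most $\exp[-\{1+o(1)\}\theta_0cKLn/4]$. By a union bound, with high probability no kernel of an induced subgraph contains such a $y$. A uniform element of the kernel violates each unlinked pair with probability $1-1/p\ge1/2$. So at most $\theta_0N$ compatible pairs in $S$ are unlinked. Call a compatible pair \emph{bad} if it is unlinked or has an endpoint outside $S$. At most $\theta N$ pairs are bad.

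Choose a uniform node $i$, a uniform node $i'$ in its community, a uniform other type $\ell$, and a uniform node $j\in V_\ell$ compatible with $i$. One of $\{i,j\}$ and $\{i',j\}$ is bad with probability at most $2\theta+o(1)$. If $i$ and $i'$ are not in a common group, this is certain for at least $L-1$ choices of $\ell$, because two projections determine $\hat Y_i-\hat Y_{i'}$. Hence they fail to share a group with probability at most $3\theta+o(1)$.

Every group lies in one community. Let $\sigma_C$ be the proportion of community $C$ in its largest group. The average of $1-\sigma_C$ is then at most $3\theta+o(1)$. If $\sigma_C\ge2/3$, that group is among the $q$ largest of its type, since no community can hold two groups so large. Otherwise $1\le3(1-\sigma_C)$. In both cases at most a proportion $3(1-\sigma_C)$ of $C$ is misclassified.
\end{proof}

The next lemma adapts the uncolouring procedure of \citet{ak}.

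\begin{lemma}\label{lem:types}
Fix $K$, $p$ and $\zeta>0$, and let $D$ be large enough. In the scaffolded model, a polynomial-time algorithm finds, with high probability, a set $S$ omitting at most $\zeta n$ nodes, the exact partition of $S$ by type, and the first index $k$ of each type.
\end{lemma}

\begin{proof}
Condition on a balanced assignment, and take $D\ge p$. Implied constants depend only on $K$. Call the types $(k,r)$ and $(k,r')$, $r\ne r'$, \emph{partners}. We use the following property:
\begin{equation}\label{eq:sep}
\text{for types }z\ne z^*,\text{ some partner of }z\text{ is never adjacent to }z^*.
\end{equation}
Indeed, let $z=(k,r)$ and $z^*=(\ell,r')$. If $\ell=k$, take $z^*$ itself. Otherwise take $(k,r'')$ with $r''\notin\{r,r'\}$.

\emph{Step 1: approximate types.} Theorem 1.1 of \citet{llv} gives the following. In a graph on $N$ nodes with independent edges of probability at most $d/N$, deleting the edges at all nodes of degree above $2d$ yields a matrix $A'$ with $\|A'-EA\|=O(d^{1/2})$, with high probability. Apply this with $d=12K^2D$.

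Let $P$ be the matrix of scaffold edge probabilities. It has rank at most $4K$, and $\|EA-P\|\le Lc+o(1)$. The best rank-$4K$ approximation $\hat P$ of $A'$ satisfies
\[
\|\hat P-P\|_{\mathrm F}^2\le32K\|A'-P\|^2=O(D).
\]
Put $\varrho=D/(20n^{1/2})$. Rows of $P$ are equal within a type and, by \eqref{eq:sep}, at least $10\varrho$ apart between types. All but $O(n/D)$ rows of $\hat P$ are within $\varrho$ of the corresponding row of $P$; call these rows good.

Repeat $4K$ times: among balls of radius $2\varrho$ centred at rows of $\hat P$, choose one containing the most unassigned rows, and make those rows a part. Assign leftover rows arbitrarily. Each ball contains good rows of at most one type, and a ball centred at a good row contains all good rows of its type. So each round takes all but $O(n/D)$ nodes of a new type, and only $O(n/D)$ nodes are misplaced.

For any two parts, $n/D$ times the average of $\hat P$ over them is within $O(D^{-1/2})$ of $\omega_k(r,r')$ if their types are partners, and of zero otherwise. Rounding identifies the three partners of each part. The least of its three weights is its index $k$.

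\emph{Step 2: small sets are sparse.} With high probability, every non-empty set $T$ of at most $n/(100K)$ nodes spans fewer than $D|T|/8$ edges. Indeed, edge probabilities are at most $3KD/n$, so for large $D$ the failure probability is at most
\[
\sum_{1\le t\le n/(100K)}\left\{\frac{4eKn}{t}\Bigl(\frac{12eKt}{n}\Bigr)^{D/8}\right\}^t=o(1).
\]

\emph{Step 3: removing all errors.} Repeatedly delete any node with fewer than $D/4$ undeleted neighbours in one of the three partners of its part. Let $S$ be the set that remains.

Let $B$ contain the misplaced nodes, and the nodes with fewer than $D/2$ neighbours in some true partner type. Put $b=\lfloor\min\{\zeta,1/(100K)\}n/2\rfloor$. Step 1, the Chernoff bound and the law of large numbers give $|B|\le b$ with high probability, for large $D$. When a node outside $B$ is deleted, it has more than $D/4$ neighbours that are in $B$ or already deleted. If $b$ such nodes were deleted, the first $b$ of them together with $B$ would form a set of at most $2b$ nodes spanning more than $bD/4$ edges. This contradicts Step 2, so at most $2b\le\zeta n$ nodes are deleted.

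Finally, let $T$ be the set of misplaced nodes in $S$. Suppose $i\in T$ lies in the part for $z$ and has true type $z^*$. It has at least $D/4$ neighbours in $S$ in the part for the partner supplied by \eqref{eq:sep}, and all of these must be misplaced. Thus $T$ spans at least $D|T|/8$ edges. Since $T\subseteq B$, Step 2 shows that $T$ is empty.
\end{proof}

To prove the theorem, take a prime $p\in[K,2K]$ and $a_{k\ell}=(1,k+\ell)^\top$. Choose $K$ so large that $9\theta_0\le\varepsilon/3$ and $1/q\le\varepsilon/2$. Set $\zeta=\varepsilon/30$, and choose $D$ by Lemma~\ref{lem:types}.

For part (a), run the algorithm of Lemma~\ref{lem:types}. Impose \eqref{eq:kernel} on every edge in $S$ whose endpoints have different first indices $k\ne\ell$, and cluster each type as in Lemma~\ref{lem:robust}. The equations split into four systems, one for each $r$, and each comes from an induced subgraph of a finite-plane model. Lemma~\ref{lem:robust} gives accuracy at least $1-9\theta-o(1)\ge1-\varepsilon$ with high probability.

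For part (b), note that given the types, the scaffold edges are independent of the labels and of all other edges. In the limiting tree, the conditional law of the root label thus depends only on its component after scaffold edges are removed. The proof of Proposition~\ref{prop:fail}(a) bounds the accuracy by $1/q+C\eta$, which is at most $\varepsilon$ for small $\eta$.

For polynomials, condition on the types and the scaffold edges. When all types have size at most $\{1+o(1)\}n$, the argument of Appendix~\ref{app:fail} applies, with the factor $1+o(1)$ absorbed into $c'$. If $u$ and $v$ lie in different copies, the correlation is zero. By the Cauchy--Schwarz inequality, the remaining type assignments contribute at most $\exp(-n^{1/4}/2)\{E\varphi(A)^2\}^{1/2}$. \qed

\end{document}
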